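\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pr}{\operatorname{pr}}
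\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Roots and smoothings of threefold singularities]{Roots of Looijenga pairs and smoothings of Gorenstein threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smoothing components of every canonical Gorenstein threefold singularity, isolated or not, that contains a cusp singularity as a Cartier divisor. Outside the trivial case of hypersurfaces, they correspond to the decompositions of the monodromy of this divisor into simple roots of a Looijenga pair. When the monodromy is unipotent, these are the members of one linear system on a rational surface that consist of $(-2)$-curves. No torus action is assumed. For the toric singularity of a polygon $P$ we obtain the correspondence conjectured by Corti, Filip and Petracci between smoothing components and $0$-mutable Laurent polynomials with Newton polygon $P$.
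\end{abstract}

\maketitle

\section{Introduction}

Many Fano and Calabi--Yau threefolds are found by smoothing a singular variety that is easier to write down. The local problem behind this method is to decide whether a given canonical Gorenstein threefold singularity can be smoothed, and to list its smoothing components.

For two classes of surface singularities this problem has a good answer. The components of a quotient singularity were described by Koll\'ar and Shepherd-Barron \cite{KS88}. For cusps, Looijenga \cite{Loo81} proposed a smoothability criterion in terms of rational surfaces with an anticanonical cycle. It was proved by Gross, Hacking and Keel \cite{GHK15a} and by Engel \cite{Eng18}. The smoothing components of a cusp were studied by Engel and Friedman \cite{EF21}, and were recently determined by Park and Shin \cite{PS26}.

In dimension three, attention has centred on the toric singularities $X_P$ attached to lattice polygons $P$. When $X_P$ is isolated, Altmann \cite{Alt97} described its components by Minkowski decompositions of $P$. For arbitrary $P$, Corti, Filip and Petracci \cite[Conjecture~A]{CFP22} predicted that the smoothing components correspond to the $0$-mutable Laurent polynomials with Newton polygon $P$. These are the products of irreducible polynomials that can be mutated to a monomial. Filip \cite{Fil25} constructed a deformation of $X_P$ from the mutations of any Laurent polynomial, and showed that it is a smoothing in the $0$-mutable case. Related constructions appear in \cite{CHP24} and \cite{Gra25}. These works produce smoothings, but they do not show that there are no others.

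We prove a classification that needs no torus action. Let $X$ be a canonical Gorenstein threefold singularity, and suppose that some function $w$ on $X$ cuts out a cusp singularity $H$. Every $X_P$ has such a function (Section~\ref{sec:toric}), and so does the total space of any smoothing of a cusp. If $H$ is a hypersurface singularity, then so is $X$, and $X$ has exactly one smoothing component. We exclude this case.

The function $w$ determines a Looijenga pair $(Y,D)$ up to deformation, where $D$ is the cycle dual to $H$. The lattice $\Lambda=D^\perp\subset\Pic Y$ is hyperbolic and contains a root system. The simple roots form a set $\Pi$, which may be infinite and need not be linearly independent. They are the $(-2)$-curves disjoint from $D$ on the deformation $Y_e$ of $Y$ with trivial period point. The monodromy $m$ of $w$ is an affine transformation of $\Lambda$. Some power $m^k$ is the translation $t_{k\lambda}$ by a vector $k\lambda$ with $\lambda^2>0$, and we may assume that $(\lambda,\alpha)\geq0$ for all $\alpha\in\Pi$. Let $J\subset\Pi$ be the finite set of simple roots orthogonal to $\lambda$, and let $\tW_J$ be its affine Weyl group. A \emph{root decomposition} of $m$ is a finitely supported function $\nu\colon\Pi\setminus J\to\NN$ such that
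$$
m\in t_{|\nu|}\tW_J,\qquad\text{where }|\nu|:=\sum_\alpha\nu_\alpha\alpha .
$$
Our main result is the following.

\begin{theorem}\label{th:main}
Let $X$ be a canonical Gorenstein threefold singularity, and let $w$ be a function on $X$ that cuts out a cusp which is not a hypersurface. The smoothing components of $X$ are in bijection with the root decompositions of the monodromy of $w$. In particular there are finitely many of them, and $X$ is smoothable if and only if a root decomposition exists.

If $m=t_\lambda$, the smoothing components are in bijection with the members of the linear system $|\lambda|$ on $Y_e$ whose components are all $(-2)$-curves disjoint from $D$.
\end{theorem}

\begin{theorem}\label{th:toric}
For every lattice polygon $P$, the smoothing components of $X_P$ are in bijection with the $0$-mutable Laurent polynomials with Newton polygon $P$.
\end{theorem}

We work with analytic germs. For non-isolated singularities, smoothing components are defined through finite-dimensional families (Definition~\ref{def:comp}), in place of the infinite-dimensional base used in \cite{CFP22}. With this reading, Theorem~\ref{th:toric} is their Conjecture~A. We do not treat the other components of the deformation space.

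Here is the plan of the proof. We regard $X$ as an arc $\gamma$ in a smoothing component $B$ of $H$. To smooth $X$ is to move $\gamma$ off the locus of surfaces that are not Du Val. This is not always possible, because $B$ is singular. In Section~\ref{sec:prelim} we use \cite{PS26} to describe the Du Val locus of $B$ by periods, and in Section~\ref{sec:mon} we determine the periods along $\gamma$.

In Section~\ref{sec:indep} we enlarge $\Lambda_\RR$ so that a given finite set $S$ of simple roots becomes independent. Looijenga's invariant theory \cite{Loo80} then provides a \emph{manifold} $\hM_S$ with a boundary of codimension at least two. The first main step, in Section~\ref{sec:construct}, is that a root decomposition lifts $\gamma$ to some $\hM_S$. There it can be moved off the boundary, and a maximum principle shows that the moved arc descends to $B$. The second main step, in Section~\ref{sec:comp}, is the converse. Along an arc in the Du Val locus each simple root gives a subharmonic function. The masses of these functions form a root decomposition, and their potentials lift a whole family of arcs to $\hM_S$. Section~\ref{sec:toric} computes the roots and the monodromy in the toric case.

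Viewing a threefold as an arc of surfaces is familiar from compound Du Val singularities \cite{Pin83}. The class $\lambda$ is the monodromy invariant of \cite{FS86,EF21}; its relation to non-toric threefold singularities is discussed in \cite{AAB24}. The functions $\cY_\alpha$ below are modelled on those used by Nekrasov and Pestun \cite{NP12} for quiver gauge theories. The two substantial results on which the proof of Theorem~\ref{th:main} rests are quoted as Theorems~\ref{th:PS} and~\ref{th:Loo}. The first comes from the recent preprint \cite{PS26}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The setup}
Until Section~\ref{sec:toric}, we let $X$, $w$ and $H$ be as in Theorem~\ref{th:main}. A deformation of $X$ includes an identification of its special fibre with $X$. A \emph{smoothing} is a deformation over $(\CC,0)$ whose other fibres are smooth.

\begin{definition}\label{def:comp}
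Call two smoothings related if both are induced from one deformation over an irreducible germ. A \emph{smoothing component} is a class of the equivalence relation that this generates.
\end{definition}

For an isolated singularity these classes correspond to the irreducible components of the miniversal base with smooth general fibre.

The map $w\colon X\to\CC$ is a deformation of $H$, so it is induced by an arc $\gamma\colon\Delta\to\Def(H)$ in the miniversal base. Here $\Delta=\{|w|\leq r\}$, and we shrink $r$ when necessary. Since $X$ is canonical, the fibres over $\Delta^*=\Delta\setminus\{0\}$ have at worst Du Val singularities. We may assume that their type is constant. By openness of versality $\Def(H)$ is smooth along $\gamma(\Delta^*)$. Hence $\gamma$ lies in a unique irreducible component $B$, which is a smoothing component of $H$. Let $B^\circ\subset B$ be the Zariski open set over which the fibres are smooth or Du Val.

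\begin{definition}
Let $T$ be a normal germ. A \emph{family of arcs} is a holomorphic map $\Phi\colon\Delta\times T\to B$ with $\Phi_0=\gamma$. It is \emph{good} if
$$
T^\circ:=\{t\in T\mid \Phi_t(\Delta)\subset B^\circ\}
$$
is nonempty.
\end{definition}

The set $\Phi^{-1}(B\setminus B^\circ)$ is finite over $T$. So for a good family $T^\circ$ is Zariski open, dense and connected. Pulling back the miniversal family by $\Phi$ gives a deformation of $X$ over $T$. Every deformation of $X$ over $T$ arises in this way: extend $w$ to the total space and apply versality.

\subsection{Looijenga pairs and roots}\label{sub:roots}
A \emph{Looijenga pair} $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle of rational curves. Let $\Lambda\subset\Pic Y$ be the orthogonal complement of the components of $D$. A \emph{root} is a class in $\Lambda$ that is represented by a smooth rational curve on some deformation of the pair. It has square $-2$ and defines a reflection $s_\alpha(y)=y+(y,\alpha)\alpha$. These reflections generate the Weyl group $W$, and the roots generate a lattice $Q\subset\Lambda$. We use two known facts.

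\begin{enumerate}
\item[(R1)] Each deformation class contains a pair $Y_e$ with trivial period point. Its $(-2)$-curves disjoint from $D$ form a system of simple roots \cite[Section~3]{GHK15b}.
\item[(R2)] A class of square $-2$ is a root if and only if it is represented by a smoothly embedded sphere in $Y\setminus D$.
\end{enumerate}
For the nontrivial direction of (R2), note that the Dehn twist in such a sphere is a diffeomorphism of $Y$ that fixes $D$ and preserves the positive cone. It therefore preserves the generic ample cone, and a class of square $-2$ whose reflection does so is a root \cite[Sections~5 and~6]{Fri15}.

Now let $(Y,D)$ be the pair that Looijenga \cite{Loo81} attaches to $B$. The Milnor fibre $F$ of $B$ is diffeomorphic to $Y\setminus D$. The space $V:=\Lambda_\RR$ is hyperbolic, and $H_2(F,\ZZ)\cong\ZZ\theta\oplus\Lambda$, where $\theta$ is the class of a torus in the link and spans the radical. Let $K\subset V$ be the interior of the intersection of $V$ with the closed generic ample cone. Let $\Gamma\supset W$ be the group of isometries of $\Pic Y$ that preserve the generic ample cone and each component of $D$. The groups
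$$
\tW:=Q\rtimes W\ \subset\ G:=\Lambda\rtimes\Gamma
$$
act properly discontinuously on $V+iK$. The subgroup $\tW$ is normal. It is generated by the reflections in the \emph{mirrors} $(z,\alpha)=n$, where $\alpha$ is a root and $n\in\ZZ$.

We fix the simple roots $\Pi$ of (R1), so that $(\alpha,\beta)\geq0$ for distinct $\alpha,\beta\in\Pi$. For $S\subset\Pi$ we write $W_S$ and $Q_S$ for the group and the lattice generated by $S$. A vector $y$ is \emph{$S$-dominant} if $(y,\alpha)\geq0$ for all $\alpha\in S$, and \emph{dominant} if this holds for $S=\Pi$. As for any Coxeter group,
\begin{equation}\label{eq:dom}
gy-y\in\sum_{\alpha\in S}\RR_{\geq0}\,\alpha\qquad\text{if $y$ is $S$-dominant and $g\in W_S$.}
\end{equation}

\subsection{Periods}
Let $K^*$ be the dual cone of $K$. For $y\in K$ and $R>0$ put
$$
h(y):=\min\{(\xi,y)\mid 0\neq\xi\in K^*\cap\Lambda\},\qquad
\cD_R:=\{z\in V+iK\mid h(\im z)>R\}.
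$$
Let $\cD'_R\subset\cD_R$ be the complement of the mirrors.

\begin{theorem}[{\cite[Theorem~III and Section~1.4]{PS26}}]\label{th:PS}
For large $R$ the group $G$ acts freely on $\cD'_R$, and there are compatible holomorphic maps $\pi\colon\cD'_R\to B$ that identify $\cD'_R/G$ with an open subset $B_R$ of the locus of smooth fibres. Every neighbourhood of $0$ contains some $B_R$, and every $B_R$ contains all points with smooth fibre in some neighbourhood of $0$. The monodromy of $(v,g)\in G$ on $H_2(F,\ZZ)$ is
\begin{equation}\label{eq:action}
n\theta+a\mapsto\big(n-(v,ga)\big)\theta+ga .
\end{equation}
\end{theorem}

Here $z$ is a period vector. The miniversal family carries a generator $\Omega$ of its relative dualizing sheaf with $\int_\theta\Omega=1$, and the period of $a\in\Lambda$ over $\pi(z)$ is $(z,a)$ modulo $\ZZ$. We need to fill in the mirrors. Fix a large $R$. The bounded map $\pi$ extends to $\cD_R$. Shrink $B$ so that all its smooth fibres lie over $B_{R+1}$, and put $\cD:=\pi^{-1}(B)\subset\cD_R$.

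\begin{proposition}\label{prop:cover}
The map $\pi$ induces an isomorphism $\cD/G\cong B^\circ$. Locally it is the base change that simultaneously resolves the Du Val points, and every stabilizer in $G$ is generated by reflections in mirrors. In particular,
$$
\cN:=\cD/\tW\longrightarrow B^\circ
$$
is an unramified covering.
\end{proposition}

\begin{proof}
Let $z_j\in\cD'_R$ converge to $z\in\cD$, and let $F_j$ be the fibre over $\pi(z_j)$. As $H_2(\partial F_j,\RR)=\RR\theta$, the form $\im\Omega$ is exact on $\partial F_j$, with primitives that are bounded in $j$. Since $\Omega\wedge\Omega=0$, Stokes' theorem gives
$$
\int_{F_j}\Omega\wedge\overline\Omega=2\int_{F_j}\im\Omega\wedge\im\Omega=2(\im z_j)^2+O(1).
$$
By Fatou's lemma $\Omega$ is square integrable on the fibre over $\pi(z)$. The singularities of this fibre are therefore rational and Gorenstein, so $\pi(z)\in B^\circ$.

Conversely, let $b\in B^\circ$. Let $\widetilde B\to(B,b)$ be the Galois cover over which the family has a simultaneous resolution. It is smooth, and its group $W_b$ is the Weyl group of the singularities over $b$. Their vanishing cycles project to roots. By \eqref{eq:action} and the Picard--Lefschetz formula, $W_b$ is thus a subgroup of $G$ generated by reflections in mirrors. The local system $H_2$ is trivial on $\widetilde B$, so a branch $\wp$ of $\pi^{-1}$ is single valued off the discriminant. For $0\neq\xi\in K^*$ the function $(\xi,\wp)$ takes values in the upper half plane, and so extends to $\widetilde B$ with values there. We obtain a $W_b$-equivariant map $\wp\colon\widetilde B\to\cD$ such that $\pi\circ\wp$ is the quotient by $W_b$.

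Let $z$ be the image of the centre of $\widetilde B$. Since $\dim\widetilde B=\dim\cD$, both $\wp$ and $\pi$ are finite and open there, and
$$
|W_b|\leq|G_z|\leq\deg_z\pi\leq|W_b| .
$$
So $G_z=W_b$, and $\wp$ is a local isomorphism. Thus $\cD/G\to B^\circ$ has an open local section near every point. It is injective on a dense open set, and hence it is an isomorphism.
\end{proof}

\section{The monodromy of the cusp section}\label{sec:mon}

Write $w=e^{2\pi i\tau}$. The singularity type is constant along $\gamma(\Delta^*)$, so $\gamma$ lifts to a holomorphic map $\tau\mapsto z(\tau)\in\cD$ on a half plane. We have $z(\tau+1)=m\,z(\tau)$ for some $m\in G$. By Proposition~\ref{prop:cover} we can take $m$ to be the monodromy of the minimal resolutions of the fibres of $w$.

\begin{lemma}\label{lem:orbit}
There are $k\geq1$ and $\lambda\in\Lambda_\QQ\cap\overline K$ with $\lambda^2>0$ such that $m^k=t_{k\lambda}$ and
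$$
z(\tau)=\lambda\tau+\varphi,
$$
where $\varphi$ is a holomorphic function of $w^{1/k}$ near $0$.
\end{lemma}

\begin{proof}
Write $m=(v,g)$. For $0\neq\xi\in K^*$ the function $(\xi,z(\tau))$ maps a half plane to the upper half plane. By the Herglotz representation, $z(\tau)/\tau$ has a limit $\lambda\in\overline K$ as $\tau\to i\infty$ in a vertical strip. Clearly $g\lambda=\lambda$. Theorem~\ref{th:PS} gives $h(\im z(\tau))\to\infty$.

Suppose that $0\neq\xi\in K^*\cap\Lambda$ is fixed by $g^k$. Then $e^{2\pi i(\xi,z)}$ is a bounded function of $w^{1/k}$ without zeros on the punctured disc. Hence
\begin{equation}\label{eq:xi}
(\xi,z)=(\xi,\lambda)\tau+(\text{holomorphic in }w^{1/k}),\qquad(\xi,\lambda)>0,
\end{equation}
where the inequality holds because $h\to\infty$.

Assume that $g$ has infinite order. The cone $K^*$ contains the closed positive cone. If $g$ is hyperbolic, an isotropic eigenvector $\xi$ gives a function $f=(\xi,z)$ with $f(\tau+1)=af(\tau)+c$, where $c$ is real and $0<a\neq1$. This contradicts the Schwarz lemma, since the hyperbolic distance from $\tau$ to $\tau+1$ tends to zero. If $g$ is parabolic, its fixed vectors in the closed positive cone form one rational isotropic ray. This ray contains $\lambda$, and an integral vector $\xi$ on it contradicts \eqref{eq:xi}.

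So $g^k=1$ for some $k$, and \eqref{eq:xi} holds for all $\xi$. This gives the formula for $z$ and shows that $m^k=t_{k\lambda}$. In particular $\lambda$ is rational and nonzero. Taking $\xi=k\lambda$ gives $\lambda^2>0$.
\end{proof}

We fix the lift $z$ so that $\lambda$ is dominant. Then $J=\{\alpha\in\Pi\mid(\lambda,\alpha)=0\}$ is a basis of a finite root system. We put $\tW_J=Q_J\rtimes W_J$, and write $\pr_J$ and $\pr_J^\perp$ for the orthogonal projections onto the span of $J$ and onto its complement. A mirror containing the whole curve $z(\tau)$ has its root orthogonal to $\lambda$. So the coset $m\tW_J$ does not depend on the choice of $m$, and root decompositions are defined as in the introduction.

\begin{lemma}\label{lem:dec}
If $\nu$ is a root decomposition, then
\begin{equation}\label{eq:dec}
\lambda=\sum_{\alpha\notin J}\nu_\alpha\alpha+\sum_{\beta\in J}x_\beta\beta
\end{equation}
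for unique rational numbers $x_\beta\geq0$. There are only finitely many root decompositions. If $m=t_\lambda$, then \eqref{eq:dec} identifies them with the expressions of $\lambda$ as a sum of simple roots.
\end{lemma}

\begin{proof}
The map $m$ translates $\pr_J^\perp z$ by $\pr_J^\perp|\nu|$. Thus $\lambda=\pr_J^\perp|\nu|$, which gives \eqref{eq:dec}. Pairing with $J$ shows that $Cx$ has the nonnegative entries $(|\nu|,\beta)$, where $C$ is the Cartan matrix of $J$. The entries of $C^{-1}$ are nonnegative, so $x\geq0$. Next, $\sum\nu_\alpha(\lambda,\alpha)=\lambda^2$, and only finitely many roots satisfy $0<(\lambda,\alpha)\leq\lambda^2$. Finally, if $m=t_\lambda$, the condition on $\nu$ says that $\lambda-|\nu|\in Q_J$.
\end{proof}

\section{Making the simple roots independent}\label{sec:indep}

Let $S\subset\Pi$ be a finite set containing $J$. Put $V_S:=\RR^S\oplus V$, with coordinates $x=(\eta,v)$ and standard basis $e_\alpha$ of $\RR^S$. Define
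$$
p\colon V_S\to V,\qquad p(\eta,v)=v+\sum_{\alpha\in S}\eta_\alpha\alpha,\qquad s_\alpha(x)=x+(p(x),\alpha)\,e_\alpha .
$$
These reflections satisfy the Coxeter relations. So $W_S$ acts on $V_S$, the map $p$ is equivariant, and $v$ is invariant. We call $x$ dominant if $p(x)$ is $S$-dominant. Then \eqref{eq:dom} holds in $V_S$, with $e_\alpha$ in place of $\alpha$. Let $I_S$ be the union of the orbits of the dominant points with finite stabilizer, and put
$$
\cM_S:=(V_S+iI_S)/(\ZZ^S\rtimes W_S).
$$
A subset of $S$ is \emph{special} if its Dynkin diagram has no component of finite type.

\begin{theorem}[{\cite{Loo80}; see also \cite[Chapter~II]{Loo81}}]\label{th:Loo}
The space $\cM_S$ is a dense open subset of a Stein manifold $\hM_S$. The boundary is an analytic set. It consists of a stratum of codimension $|S'|\geq2$ for each nonempty special subset $S'\subset S$, and this stratum is a quotient of the image of $V_S+iI_S$ modulo $\CC^{S'}$. Suppose that $\mu\in\sum_{\alpha\in S'}\RR_{>0}e_\alpha$ is dominant, that $x_j\to x$ in $V_S+iI_S$, and that $s_j\to+\infty$. Then the images of $x_j+is_j\mu$ converge to the image of $x$ in this stratum.
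\end{theorem}

Looijenga assumes that the forms $(p(\cdot),\alpha)$ are linearly independent. To reduce to that case, add invariant coordinates $b\in\RR^S$ and use the forms $(p(\cdot),\alpha)+b_\alpha$. The resulting map $b$ to $\CC^S$ is a submersion on every stratum of his manifold, and $\hM_S$ is the fibre $b=0$.

We now compare $\cM_S$ with $\cN$. The imaginary part of a point of $\cN$ has a unique dominant representative $y$. Let $\cN_S\subset\cN$ be the open set where $(y,\alpha)>0$ for all $\alpha\in\Pi\setminus S$. The hyperplanes $\alpha^\perp$ are locally finite in the positive cone, so every compact subset of $\cN$ lies in some $\cN_S$. Let $U_S\subset\cD$ be the set of points whose imaginary part is $W_S$-conjugate to such a vector $y$. Then $\cN_S=U_S/(Q\rtimes W_S)$. Put
$$
\cM_S^\circ:=p^{-1}(U_S)/(\ZZ^S\rtimes W_S)\subset\cM_S,\qquad A_S:=p^{-1}(Q)/\ZZ^S,
$$
where both preimages are taken in $V_S\otimes\CC$.

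\begin{lemma}\label{lem:bundle}
The map $q\colon\cM_S^\circ\to\cN_S$ induced by $p$ is a holomorphic principal bundle for the abelian Lie group $A_S$.
\end{lemma}

\begin{proof}
The group $\ZZ^S\rtimes W_S$ is normal in $p^{-1}(Q)\rtimes W_S$ with quotient $A_S$. Hence $A_S$ acts on $\cM_S^\circ$, and its orbits are the fibres of $q$. Suppose that an element $g$ of the larger group fixes $x$. By Proposition~\ref{prop:cover}, its image in $G$ is a product of reflections in mirrors through $p(x)$. Their roots are orthogonal to $\im p(x)$, so they lie in $W_S\cdot S$. These reflections lift to reflections in $\ZZ^S\rtimes W_S$ that fix $x$. The product of the lifts differs from $g$ by a translation fixing $x$, so it equals $g$. Thus $A_S$ acts freely. An affine section of $p$ through $x$ that is equivariant for the finite stabilizer gives a local trivialization.
\end{proof}

For a point of $\cM_S$, let $y_\alpha$ denote the $e_\alpha$-coordinate of the dominant representative of its imaginary part. The next observation drives both halves of the proof.

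\begin{lemma}\label{lem:super}
Along any holomorphic map from a disc to $\cM_S$, each $y_\alpha$ is continuous and superharmonic.
\end{lemma}

\begin{proof}
Near a given point, pass to a branched cover with coordinate $s$ and choose a holomorphic lift $x(s)$ with $\im x(0)$ dominant. Let $W_0\subset W_S$ be the finite stabilizer of $\im x(0)$. For small $s$, some element of $W_0$ makes $\im x(s)$ dominant. By \eqref{eq:dom},
\begin{equation}\label{eq:min}
y_\alpha=\min_{g\in W_0}\im\eta_\alpha(g\,x(s)),
\end{equation}
which is a minimum of finitely many harmonic functions.
\end{proof}

A point of $q^{-1}(\cN_J)$ has a representative $(\eta,v)$ with dominant imaginary part. It is unique up to $\ZZ^S\rtimes W_J$. So for $\alpha\in S\setminus J$ we have a holomorphic function without zeros
$$
\cY_\alpha:=e^{2\pi i\eta_\alpha}\quad\text{on }q^{-1}(\cN_J),\qquad\log|\cY_\alpha|=-2\pi y_\alpha .
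$$

\begin{lemma}\label{lem:coord}
The map
$$
(q,\cY,\pr_Jv)\colon q^{-1}(\cN_J)\to\cN_J\times(\CC^*)^{S\setminus J}\times\CC J
$$
is a Galois covering whose group is a discrete subgroup of $A_S$.
\end{lemma}

\begin{proof}
The map is equivariant for the homomorphism $A_S\to(\CC^*)^{S\setminus J}\times\CC J$ given by the same formulas. The Lie algebra of $A_S$ consists of the vectors $(\eta,-\sum\eta_\alpha\alpha)$. As $J$ is linearly independent, the homomorphism is an isomorphism on Lie algebras. It is therefore surjective with discrete kernel.
\end{proof}

\section{Constructing smoothings}\label{sec:construct}

If $m\in\tW$, then $z$ defines a lift $\gamma_\cN\colon\Delta^*\to\cN$ of $\gamma$. Choose $R_1$ such that $\pi(\cD_{R_1})$ is relatively compact in $B$. By Lemma~\ref{lem:orbit} and its proof we may shrink $\Delta$ so that $h(\im z)>R_1$ and $\gamma_\cN(\Delta^*)\subset\cN_J$.

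In this section we fix a root decomposition $\nu$ and put $S=J\cup\supp\nu$.

\begin{proposition}\label{prop:arc}
There is a holomorphic arc $\tg_\nu\colon\Delta\to\hM_S$ which over $\Delta^*$ is a lift of $\gamma_\cN$ to $\cM_S^\circ$ with $\cY_\alpha=w^{\nu_\alpha}$ and $\pr_Jv=0$.
\end{proposition}

\begin{proof}
Let $\mu\in\RR^S$ be the vector of coefficients in \eqref{eq:dec}, so that $p(\mu)=\lambda$. Write $\pr_J\varphi=\sum_{\beta\in J}\varphi_\beta\beta$, and put
$$
x(\tau):=\Big(\mu\tau+\sum_{\beta\in J}\varphi_\beta e_\beta,\ \pr_J^\perp\varphi\Big).
$$
Then $p(x(\tau))=z(\tau)$. Write $m=t_{|\nu|}m_0$ with $m_0\in\tW_J$, and lift it to $\tilde m=t_\nu m_0\in\ZZ^S\rtimes W_S$. The points $x(\tau+1)$ and $\tilde m\,x(\tau)$ have the same image under $p$, the same coordinate $v$, and the same $\eta_\alpha$ for $\alpha\notin J$. Since $J$ is independent, they are equal. So $x$ defines the required lift over $\Delta^*$.

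The vector $\mu$ is dominant and has nonnegative entries. Its support is special. Indeed, on a component of finite type with Cartan matrix $C$, the positive vector $\mu'$ of its entries would satisfy $C\mu'\leq0$, and this is impossible because $C$ is positive definite. By Theorem~\ref{th:Loo} the lift has a limit in $\hM_S$ as $w\to0$. It therefore extends holomorphically.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $T$ be a normal germ and let $\Psi\colon\Delta\times T\to\hM_S$ be holomorphic, with $\Psi_0=\tg_\nu$. Suppose that $\Psi_t$ misses the boundary for some $t$ arbitrarily near $0$. Then $\Psi_t(\Delta)\subset\cM_S^\circ$ for all such small $t$, and the images of these arcs in $B$ extend to a good family of arcs over $T$.
\end{proposition}

\begin{proof}
The preimage of the boundary is finite over $T$, so these $t$ form a dense Zariski open set. Fix a small one, and consider on $\Delta$ the $S$-dominant vector
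$$
y=\im v+\sum_{\alpha\in S}y_\alpha\alpha .
$$
On $\partial\Delta$ it is close to the corresponding vector for $\tg_\nu$. There it lies in the convex set
$$
\{y\in K\mid h(y)>R_1,\ (y,\alpha)>0\text{ for all }\alpha\in\Pi\setminus S\}.
$$
Let $\bar y$ be the harmonic extension of $y|_{\partial\Delta}$, which takes values in the same set. The function $\im v$ is harmonic, so Lemma~\ref{lem:super} gives
\begin{equation}\label{eq:above}
y=\bar y+\sum_{\alpha\in S}c_\alpha\alpha,\qquad c_\alpha\geq0 .
\end{equation}
In particular $(y,\alpha)>0$ for $\alpha\in\Pi\setminus S$.

Let $0\neq\xi\in K^*\cap\Lambda$. Its $W_S$-orbit contains an $S$-dominant vector $\xi'$: take one that minimizes the pairing with a strictly dominant vector of $K$. By \eqref{eq:dom} and \eqref{eq:above},
$$
(\xi,y)\geq(\xi',y)\geq(\xi',\bar y)>R_1 .
$$
Hence $y\in\overline K$. Applying the minimum principle to local lifts shows that the set where $y\in\partial K$ is open. It is also closed and misses $\partial\Delta$, so it is empty. Thus $\Psi_t(\Delta)\subset\cM_S^\circ$, and its image in $B$ lies in $\pi(\cD_{R_1})$. By the Riemann extension theorem these arcs extend to a map $\Phi\colon\Delta\times T\to B$. The arc $\Phi_0$ agrees with $\gamma$ on $\partial\Delta$, and hence everywhere.
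\end{proof}

\begin{corollary}\label{cor:exist}
There is such a map $\Psi$ over $T=(\CC,0)$ that induces a smoothing of $X$.
\end{corollary}

\begin{proof}
Shrink $\Delta$ so that $\tg_\nu(\Delta)$ lies in a coordinate chart of $\hM_S$. By the Remmert--Stein theorem, the closure of the branch divisor of $V_S+iI_S\to\cM_S$ is a hypersurface. Let $f$ be a reduced local equation for it. Consider
$$
\Psi(w,t)=\tg_\nu(w)+t'+wt'',
$$
where $t=(t',t'')$ ranges over pairs of small vectors. The map $(\Psi,\partial_w\Psi)$ is a submersion. So the analytic set
$$
Z=\Psi^{-1}(\hM_S\setminus\cM_S)\cup\{f\circ\Psi=\partial_w(f\circ\Psi)=0\}
$$
has codimension at least two. Blow up $\Delta\times\{0\}$. The strict transform of $Z$ meets the exceptional divisor in a set of dimension less than that of the space of directions in $t$. Hence, on a general line through $0$, the set $\Delta\times\{t\}$ misses $Z$ for all small $t\neq0$.

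Apply Proposition~\ref{prop:descent} to this line. The map $\cM_S^\circ\to B^\circ$ is a submersion, and the branch divisor is the preimage of the discriminant. So for $t\neq0$ the arc $\Phi_t$ meets the discriminant only at smooth points, and transversally. The corresponding surfaces have a single node, and the threefold over $\Phi_t$ is smooth.
\end{proof}

\section{The smoothing components}\label{sec:comp}

\subsection{The root decomposition of a good family}
Let $\Phi$ be a good family of arcs. The loop $\gamma|_{\partial\Delta}$ is then contractible in $B^\circ$, so $m\in\tW$ and $\gamma_\cN$ is defined. For small $t\in T^\circ$ let $\delta_t\colon\Delta\to\cN$ be the lift of $\Phi_t$ that is close to $\gamma_\cN$ on $\partial\Delta$. It depends holomorphically on $t$, and
\begin{equation}\label{eq:annulus}
\delta_t\big(\{\epsilon(t)\leq|w|\leq r\}\big)\subset\cN_J,\qquad\text{where }\epsilon(t)\to0\text{ as }t\to0 .
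\end{equation}

Choose a finite set $S\supset J$ with $\delta_t(\Delta)\subset\cN_S$. By Lemma~\ref{lem:bundle} there is a lift $\tilde\delta_t\colon\Delta\to\cM_S^\circ$. For $\alpha\in S\setminus J$ let $\nu_\alpha$ be the winding number of $\cY_\alpha\circ\tilde\delta_t$ on $\partial\Delta$, and put $\nu_\alpha=0$ for $\alpha\notin S$.

Another lift multiplies $\cY_\alpha$ by a function without zeros on $\Delta$. If $S$ is enlarged, the new coordinates $\eta_\alpha$ can be taken to be zero. So $\nu$ is independent of both choices. Both can be made locally uniformly in $t$, so $\nu$ is constant on the connected set $T^\circ$. By \eqref{eq:annulus} it does not change when $r$ shrinks. We denote it by $\nu(\Phi)$.

\begin{lemma}\label{lem:nu}
The function $\nu=\nu(\Phi)$ is a root decomposition, and one can take $S=J\cup\supp\nu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:super}, the function $-2\pi y_\alpha$ is subharmonic along $\tilde\delta_t$. Near $\partial\Delta$ it equals $\log|\cY_\alpha|$. So $\nu_\alpha$ is the total mass of its Riesz measure, and $\nu_\alpha\geq0$.

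The covering $U_J/\tW_J\to\cN_J$ has group $Q/Q_J$. By the definition of $\nu$, its monodromy along $\delta_t|_{\partial\Delta}$ is the class of $|\nu|$. Along the homotopic loop $\gamma_\cN|_{\partial\Delta}$ it is the class of $m$. Hence $m\in t_{|\nu|}\tW_J$.

Now suppose that $\alpha\in S\setminus J$ and $\nu_\alpha=0$, so that $y_\alpha$ is harmonic. Let $y$ be the dominant imaginary part of $\delta_t$. We must show that the closed set $\{(y,\alpha)=0\}$ is empty. At a point of this set, the group $W_0$ in \eqref{eq:min} contains $s_\alpha$. Each function $\im\eta_\alpha(g\,x(s))-y_\alpha$ with $g\in W_0$ is harmonic and nonnegative, and vanishes at $s=0$. So it vanishes identically. Given $s$, choose $g$ such that $\im g\,x(s)$ is dominant. Comparing $g$ with $s_\alpha g$ gives $(y,\alpha)=0$ at $s$. The set is therefore open. It misses $\partial\Delta$, so it is empty.
\end{proof}

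\begin{proposition}\label{prop:lift}
Let $\Phi$ be a good family, let $\nu=\nu(\Phi)$ and let $S=J\cup\supp\nu$. Then $\Phi$ arises by Proposition~\ref{prop:descent} from a holomorphic map $\Psi\colon\Delta\times T\to\hM_S$ with $\Psi_0=\tg_\nu$.
\end{proposition}

\begin{proof}
We normalize the lifts $\tilde\delta_t$. We may add $(k,-\sum k_\alpha\alpha)$ to them, for any holomorphic map $k\colon\Delta\to\CC^S$. For $\alpha\notin J$, choose $k_\alpha$ so that the Laurent series of $\log(\cY_\alpha w^{-\nu_\alpha})$ on $\partial\Delta$ contains only negative powers of $w$. Then choose the $k_\beta$ with $\beta\in J$ so that $\pr_Jv=0$. This procedure preserves holomorphic dependence on $t$. The result is unique up to the discrete group of Lemma~\ref{lem:coord}.

Let $\rho_{\alpha,t}$ be the Riesz measure of $-2\pi y_\alpha$. The normalization removes the harmonic term in the Riesz decomposition, so on $\partial\Delta$ we have
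$$
\cY_\alpha\,w^{-\nu_\alpha}=\exp\int\log\Big(1-\frac aw\Big)\,d\rho_{\alpha,t}(a).
$$
The measure $\rho_{\alpha,t}$ is positive of mass $\nu_\alpha$, and by \eqref{eq:annulus} it is supported in $|a|\leq\epsilon(t)$. Therefore $\cY_\alpha\to w^{\nu_\alpha}$ uniformly on $\partial\Delta$ as $t\to0$. By Lemma~\ref{lem:coord} and Proposition~\ref{prop:arc}, exactly one normalized lift is close to $\tg_\nu$ on $\partial\Delta$, and it converges to $\tg_\nu$ there.

These lifts form a holomorphic map $\Delta\times T^\circ\to\hM_S$. Embed the Stein manifold $\hM_S$ as a closed submanifold of an affine space. By the maximum principle the map is bounded, so it extends to a map $\Psi$ on $\Delta\times T$. We have $\Psi_0=\tg_\nu$ on $\partial\Delta$, and hence on $\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
We first attach a root decomposition to a smoothing $\mathcal X\to(\CC,0)$. Extend $w$ to $\mathcal X$ and add $\sum a_ix_i$, where $x_1,\dots,x_e$ are coordinates on $\mathcal X$. For $t\neq0$ and general $a$ this is a Morse function on the fibre $\mathcal X_t$. So we obtain a good family with parameters $(t,a)$. Restricting to a general arc $a=a(t)$ gives a good one-parameter family $\Phi$ that induces $\mathcal X$. Put $\nu(\mathcal X):=\nu(\Phi)$.

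\emph{This does not depend on $\Phi$.} Let $\Phi'$ be another choice. Pull $\mathcal X$ back along $(t_1,t_2)\mapsto t_1+t_2$. The two extensions of $w$, placed over the two axes, agree on $X$, so they extend to a function on the total space. This gives a deformation of $H$ with parameters $(w,t_1,t_2)$. Over $t_1t_2=0$ it is induced by $\Phi\cup\Phi'$. By versality \cite[Chapter~II.1]{GLS07}, this map extends to a family of arcs over $(\CC^2,0)$. That family is good, so $\nu(\Phi)=\nu(\Phi')$.

\emph{It depends only on the smoothing component.} Suppose that two smoothings are induced by arcs in an irreducible germ $T$. A ramified base change does not alter $\nu$, so we may assume that $T$ is normal. The construction above gives a good family over $T\times\CC^e$. Both arcs lift to arcs that meet $(T\times\CC^e)^\circ$, so they have the same $\nu$.

\emph{Every root decomposition occurs.} For the smoothing of Corollary~\ref{cor:exist} we can take $\tilde\delta_t=\Psi_t$. Its winding numbers are those of $\tg_\nu$, namely the $\nu_\alpha$.

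\emph{The decomposition determines the component.} Suppose that two smoothings have the same $\nu$. By Proposition~\ref{prop:lift} they come from maps $\Psi'$ and $\Psi''$ that extend $\tg_\nu$. In a chart of $\hM_S$ put
$$
\Psi(w,t_1,t_2):=\Psi'(w,t_1)+\Psi''(w,t_2)-\tg_\nu(w).
$$
Proposition~\ref{prop:descent} turns this into a deformation of $X$ over $(\CC^2,0)$ that induces both smoothings.

The remaining assertions follow from Lemma~\ref{lem:dec} and (R1). \qed

\subsection{Two consequences}
The threefold $X_k=\{w=s^k\}\subset X\times\CC$ is again canonical and Gorenstein, by inversion of adjunction. The function $s$ cuts out $H$ and has monodromy $m^k$. Theorem~\ref{th:main} and Lemma~\ref{lem:dec} give the following.

\begin{corollary}
Some $X_k$ is smoothable if and only if $\lambda$ is a nonnegative rational combination of simple roots.
\end{corollary}

Root decompositions also detect topology. Let $\operatorname{ht}(\nu)$ be the sum of all the coefficients in \eqref{eq:dec}.

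\begin{corollary}\label{cor:euler}
If $X$ is isolated, the Milnor fibre of the component $\nu$ has Euler characteristic
$$
\chi(F)-2\operatorname{ht}(\nu)-\kappa,
$$
where $\kappa$ is independent of $\nu$ and vanishes if $J=\emptyset$.
\end{corollary}

\begin{proof}
Up to homotopy, the Milnor fibre is obtained from $F$ by attaching a $3$-cell for each point at which the arc $\Psi_t$ of Corollary~\ref{cor:exist} meets the branch divisor. Consider
$$
\exp\Big(4\pi i\sum_{\alpha\in S}\eta_\alpha\Big)\prod_\beta\big(1-e^{2\pi i(p(x),\beta)}\big)^2,
$$
where $\beta$ runs over the positive roots in $W_S\cdot S$. The product converges on $p^{-1}(U_S)$, since the number of roots with $|(\im p(x),\beta)|\leq n$ grows polynomially in $n$. The function is invariant under $\ZZ^S$ and under each $s_\alpha$. It is a reduced equation of the branch divisor in $\cM_S^\circ$. So the number of cells is its winding number along $\tg_\nu|_{\partial\Delta}$, that is, its order at $w=0$ on $\tg_\nu$. The exponential contributes $2\operatorname{ht}(\nu)$. The roots orthogonal to $\lambda$ contribute a number $\kappa$ that depends only on $z$. The product of the other factors tends to $1$.
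\end{proof}

\section{Application to Gorenstein toric singularities}\label{sec:toric}

Let $P\subset N_\RR$ be a lattice polygon, and let $M$ be the lattice dual to $N\cong\ZZ^2$. For an edge $E$ let $\ell_E$ be its lattice length and $c_E\in M$ its primitive inner normal, and put $a_E=-\min_P\langle c_E,\cdot\rangle$. The toric boundary of $X_P$ is cut out by $u=\chi^{(0,1)}$. The function $x_E=\chi^{(c_E,a_E)}$ is a coordinate on the invariant curve $C_E$ of $E$ and vanishes on the other invariant curves. For suitable monomials $x$ and $y$, the open set $x_E\neq0$ is
\begin{equation}\label{eq:chart}
\{xy=u^{\ell_E}\}\times\CC^* .
\end{equation}

Choose a positive grading of the ring of $X_P$ by a one-parameter subgroup of the torus. Let $d$ be large and divisible, and let $n_E$ be such that $x_E^{n_E}$ has degree $d$. We put
$$
w:=u+\psi,\qquad\psi:=\sum_Ex_E^{n_E}.
$$

\subsection{The Looijenga pair of a polygon}
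Let $\overline Y$ be a smooth projective toric surface whose fan in $M$ contains the rays $c_E$. On the boundary divisor of $c_E$ blow up the point $-1$ a total of $k_E:=n_E\ell_E$ times, always on the strict transform of that divisor. The resulting pair $(Y_P,D_P)$ has trivial period point \cite[Section~2]{GHK15b}. Let $e_{E,i}$ be the total transforms of the exceptional curves. The numbers $b_{E,i}=(\beta,e_{E,i})$ identify the lattice $\Lambda_P=D_P^\perp$ with the set of integer solutions of $\sum b_{E,i}c_E=0$. We put
$$
\deg_E\beta:=\sum_ib_{E,i}.
$$
The roots $e_{E,i}-e_{E,i+1}$ form a basis $J_P$ of the kernel of $\deg=(\deg_E)_E$. Every other $(-2)$-curve disjoint from $D_P$ is defined by an irreducible Laurent polynomial in $\CC[N]$. Its Newton polygon has edge lengths $\deg_E$, and on each edge it is a monomial times a power of a binomial $1+\chi^n$. We can thus normalize its vertex coefficients to be $1$.

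By \cite[Theorem~3.5]{CFP22}, a normalized Laurent polynomial with Newton polygon $P$ is $0$-mutable if and only if all its irreducible factors define such $(-2)$-curves. The number of blow-ups plays no role here, since these curves pass through at most $\ell_E$ of the centres on each divisor.

Let $L_P$ be the pull-back of the toric divisor with polygon $P$. Fix a class
$$
\beta_P=L_P-\sum m_{E,i}e_{E,i}\in\Lambda_P,\qquad\sum_im_{E,i}=\ell_E .
$$
Then $\deg_E\beta_P=\ell_E$, and for $\beta\in\Lambda_P$ we have
\begin{equation}\label{eq:pair}
(\beta_P,\beta)=\sum_{E,i}(a_E-m_{E,i})\,b_{E,i}.
\end{equation}

\subsection{The Milnor fibration}

\begin{lemma}\label{lem:milnor}
The surface $H=\{w=0\}$ has an isolated singularity. The minimal resolution of the Milnor fibre of $w$ is diffeomorphic, as an oriented manifold, to $Y_P\setminus D_P$. Under this diffeomorphism the monodromy acts on $H_2$, by \eqref{eq:action}, as an element of $t_{\pm\beta_P}\tW_{J_P}$.
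\end{lemma}

\begin{proof}
\emph{Step 1: rescaling.} Let $\varrho$ be a sum of even powers of the absolute values of generating monomials, chosen homogeneous for the grading. Rescaling identifies the level sets of $w$ in a small ball with the surfaces
$$
Z=\{u=\varepsilon(c-\psi)\}\cap\{\varrho\leq1\},
$$
where $\varepsilon\to0$ as the ball shrinks, because $d>\deg u$. Fix $\delta>0$ so small that for $|c|\leq\delta$ the zeros of $c-\psi$ on the curves $C_E$ lie in $\{\varrho<1\}$.

For small $\varepsilon$ the surface $Z$ is close to the toric boundary, and there are three local cases.
\begin{enumerate}
\item Away from the curves $C_E$ the function $u$ is a coordinate, and $Z$ is a graph over a boundary divisor.
\item Consider a point of some $C_E$, possibly the origin, at which $c-\psi\neq0$. There is a one-parameter subgroup that fixes this point and scales $u$. Near the point, the derivative of $\log(u/(c-\psi))$ along this subgroup is invertible, so $Z$ is smooth.
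\item At a zero of $c-\psi$ on $C_E\setminus\{0\}$, the chart \eqref{eq:chart} shows that $Z$ has a point of type $A_{\ell_E-1}$.
\end{enumerate}
Moreover, $Z$ is transversal to $\{\varrho=1\}$. This is clear in case (1). In case (2), the radial field in $x_E$ becomes tangent to $Z$ after adding a bounded multiple of the generator of the subgroup, and that generator vanishes on $C_E$.

Taking $c=0$ shows that $H$ has an isolated singularity. Near the origin $w$ has no stratified critical points outside $H$. So the surfaces $Z$ with $|c|=\delta$ form the Milnor fibration.

\emph{Step 2: a torus fibration.} Replace $\psi$ by $\psi'=\sum\zeta_Ex_E^{n_E}$. Here $0\leq\zeta_E\leq1$ is a smooth function of $|x_E|$ and $|x|^2+|y|^2$ in the chart \eqref{eq:chart}. We take it to be supported in a thin tube around $C_E\cap\{|x_E^{n_E}|\geq\delta/3\}$, and equal to $1$ near $C_E\cap\{|x_E^{n_E}|\geq\delta/2\}$. Along the linear homotopy from $\psi$ to $\psi'$, the zeros in case (3) do not move and the equation stays holomorphic near them. So Step~1 applies throughout the homotopy, and for small $\varepsilon$ the resolved fibration over $|c|=\delta$ is unchanged.

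Outside the tubes, the new surface lies in the torus $\{u=\varepsilon c\}\cong N\otimes\CC^*$, and it is fibred by orbits of the compact torus. Inside a tube it is given by $xy=\varepsilon^{\ell_E}(c-\zeta_Ex_E^{n_E})^{\ell_E}$. There we fibre it by $(|x_E|,|x|^2-|y|^2)$, which has the same fibres where $\zeta_E=0$. After a small adjustment of the boundary we obtain a torus fibration over a disc, with one singular fibre for each edge. Once the $n_E$ points $x_E^{n_E}=c$ are resolved, this fibre is a cycle of $k_E$ spheres.

The resolved Milnor fibre is therefore obtained from $T^2\times D^2$ by attaching, for each edge $E$ in cyclic order, $k_E$ Lefschetz handles along parallel circles
$$
\{\arg\chi^{(c_E,0)}=\vartheta_{E,i}\}\subset T^2 .
$$
After identifying $N$ with $M$ by the determinant, this is the standard handle decomposition of $Y_P\setminus D_P$, which has one handle for each blow-up (see \cite{Sym03,EF21}). A $2$-cycle consists of multiples $b_{E,i}$ of the cores, closed up by a chain in $T^2$.

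\emph{Step 3: the monodromy.} Let $c$ turn once. Then $\arg u$ increases by $2\pi$ on $T^2\times D^2$, and the argument of each solution of $x_E^{n_E}=c$ increases by $2\pi/n_E$. Since $\chi^{(c_E,0)}=x_Eu^{-a_E}$, each $\vartheta_{E,i}$ increases by $2\pi(1/n_E-a_E)$. The total displacement of the circles of $E$ is $2\pi(\ell_E-k_Ea_E)$.

Exchanging two neighbouring circles acts on $H_2$ as the reflection in the sphere formed by their cores and the annulus between them. These exchanges generate all motions that permute the circles of $E$ with total displacement zero, and so all such motions act through $\tW_{J_P}$. Modulo this group, the monodromy is therefore the motion in which the circle $(E,i)$ makes $m_{E,i}-a_E$ full turns. This motion adds $\pm\sum(m_{E,i}-a_E)b_{E,i}$ times the class of $T^2$ to a cycle. By \eqref{eq:pair} and \eqref{eq:action}, it acts as $t_{\pm\beta_P}$.
\end{proof}

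\subsection{Proof of Theorem~\ref{th:toric}}
The projection of $\beta_P$ orthogonal to $J_P$ is $\lambda_P=L_P-\sum e_{E,i}/n_E$. For an interior point $o\in P$ and $\beta\in\Lambda_P\otimes\QQ$ we have
$$
(\lambda_P,\beta)=\sum_E\Big(\langle c_E,o\rangle+a_E-\frac1{n_E}\Big)\deg_E\beta .
$$
The coefficients are positive because $d$ is large. Hence $\lambda_P^2>0$, the class $\lambda_P$ is dominant, and the simple roots orthogonal to it are those of $J_P$.

The surface $H$ is normal and Gorenstein. It is log canonical, since it degenerates to the toric boundary. Milnor fibres of Du Val and simple elliptic singularities have negative semidefinite intersection forms. So $H$ is a cusp.

Suppose that $X_P$ is not a hypersurface. Then neither is $H$, and Theorem~\ref{th:main} applies. By Lemma~\ref{lem:milnor} and (R2) there is an isometry $\Lambda\cong\Lambda_P$ that preserves roots. After composing it with a sign and an element of $W_{J_P}$, it takes $\lambda$ to $\lambda_P$, the set $\Pi$ to the $(-2)$-curves, and $m\tW_J$ to $t_{\beta_P}\tW_{J_P}$. A root decomposition is therefore a sum of $(-2)$-curves outside $J_P$ whose total degree is $(\ell_E)_E$. Equivalently, the product of their equations has Newton polygon $P$, up to translation. These products are the $0$-mutable polynomials with Newton polygon $P$.

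If $X_P$ is a hypersurface, it has one smoothing component, and it is given by $x_1x_2=x_3^ax_4^b$ or by $x_1x_2x_3=x_4^k$. In the first case $P$ has width one, and its only $0$-mutable polynomial is $(1+x)^a+y(1+x)^b$. In the second case $P$ is $k$ times the standard triangle, and we can take $\overline Y=\mathbb P^2$. Let $C$ be the strict transform of an irreducible plane curve of degree $e$ that is disjoint from $D_P$ and is not the line $1+x+y=0$. Let $m_1,m_2,m_3$ be its largest multiplicities on the three boundary lines. Intersecting with the line gives $m_1+m_2+m_3\leq e$, so
$$
C^2\geq e^2-e(m_1+m_2+m_3)\geq0 .
$$
Thus $(1+x+y)^k$ is the only $0$-mutable polynomial. \qed

\begin{example}
Filip \cite{Fil25} lists three $0$-mutable polynomials on the triangle with vertices $(0,0)$, $(4,0)$ and $(0,5)$. By Theorem~\ref{th:toric}, this non-isolated quotient singularity has exactly three smoothing components.

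The reflexive hexagon is a sum of two triangles and also a sum of three segments. These are its two root decompositions, and their coefficients $x_\beta$ in \eqref{eq:dec} agree. By Corollary~\ref{cor:euler}, the Euler characteristic of the first Milnor fibre exceeds that of the second by $2$. This matches the classical description. The Milnor fibres are the complements of a sextic del Pezzo surface in $(\mathbb P^1)^3$ and in the flag threefold, with Euler characteristics $2$ and $0$.
\end{example}

\begin{thebibliography}{GHK15b}

\bibitem[AAB24]{AAB24} V.~Alexeev, H.~Arg\"uz and P.~Bousseau, \emph{Non-toric brane webs, Calabi--Yau 3-folds, and 5d SCFTs}, preprint, 2024.

\bibitem[Alt97]{Alt97} K.~Altmann, \emph{The versal deformation of an isolated toric Gorenstein singularity}, Invent. Math. 128 (1997).

\bibitem[CFP22]{CFP22} A.~Corti, M.~Filip and A.~Petracci, \emph{Mirror symmetry and smoothing Gorenstein toric affine 3-folds}, in: Facets of Algebraic Geometry, Vol.~I, Cambridge University Press, 2022; arXiv:2006.16885.

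\bibitem[CHP24]{CHP24} A.~Corti, P.~Hacking and A.~Petracci, \emph{Smoothing Gorenstein toric Fano 3-folds}, arXiv:2412.06500.

\bibitem[Eng18]{Eng18} P.~Engel, \emph{Looijenga's conjecture via integral-affine geometry}, J. Differential Geom. 109 (2018).

\bibitem[EF21]{EF21} P.~Engel and R.~Friedman, \emph{Smoothings and rational double point adjacencies for cusp singularities}, J. Differential Geom. 118 (2021).

\bibitem[Fil25]{Fil25} M.~Filip, \emph{Laurent polynomials and deformations of non-isolated Gorenstein toric singularities}, arXiv:2504.04486.

\bibitem[Fri15]{Fri15} R.~Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem[FS86]{FS86} R.~Friedman and F.~Scattone, \emph{Type III degenerations of K3 surfaces}, Invent. Math. 83 (1986).

\bibitem[Gr\"a25]{Gra25} T.~Gr\"afnitz, \emph{Smoothings from zero mutable Laurent polynomials via log resolutions and divisorial extractions}, arXiv:2503.18661.

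\bibitem[GLS07]{GLS07} G.-M.~Greuel, C.~Lossen and E.~Shustin, \emph{Introduction to Singularities and Deformations}, Springer, 2007.

\bibitem[GHK15a]{GHK15a} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem[GHK15b]{GHK15b} M.~Gross, P.~Hacking and S.~Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015).

\bibitem[KS88]{KS88} J.~Koll\'ar and N.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988).

\bibitem[Loo80]{Loo80} E.~Looijenga, \emph{Invariant theory for generalized root systems}, Invent. Math. 61 (1980).

\bibitem[Loo81]{Loo81} E.~Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981).

\bibitem[NP12]{NP12} N.~Nekrasov and V.~Pestun, \emph{Seiberg--Witten geometry of four dimensional $N=2$ quiver gauge theories}, arXiv:1211.2240.

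\bibitem[PS26]{PS26} H.~Park and D.~Shin, \emph{Smoothing components of cusp singularities}, arXiv:2612.21392.

\bibitem[Pin83]{Pin83} H.~Pinkham, \emph{Factorization of birational maps in dimension 3}, Proc. Sympos. Pure Math. 40, Part~2, 1983.

\bibitem[Sym03]{Sym03} M.~Symington, \emph{Four dimensions from two in symplectic topology}, Proc. Sympos. Pure Math. 71, 2003.

\end{thebibliography}

\end{document}
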